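# Anosov surfaces of every genus at least two in Euclidean three-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed orientable surface has a smooth embedding in $\mathbb R^3$ with Anosov geodesic flow if and only if its genus is at least two. The best previous bound on the minimal genus was $17{,}288{,}843{,}803$. We also prove a Nash–Kuiper theorem for such embeddings: they are $C^0$-dense among all embeddings, and their induced metrics uniformly approximate any given metric of negative curvature.

## 1. Introduction

Closed surfaces are assumed connected, and smooth means $C^\infty$. Call a closed Riemannian surface *Anosov* if its geodesic flow is Anosov.

Negatively curved surfaces are Anosov, but a closed surface in $\mathbb R^3$ always has points of positive curvature. Herman asked whether it can nevertheless be Anosov. Donnay and Pugh [DP] constructed examples of large, unspecified genus. Donnay and Visscher [DV1] gave a second construction and asked for the smallest possible genus. The sphere and the torus are excluded by theorems of Klingenberg [Kl] and Hopf [Ho]. The best known upper bound is due to Donnay and Visscher [DV2], who built an example of genus $17{,}288{,}843{,}803$. In the round $3$-sphere, Kourganoff [Ko] obtained every genus at least $11$, by a method that does not apply in $\mathbb R^3$.

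We determine exactly which genera occur.

**Theorem 1.** *A closed orientable surface has a smooth embedding in $\mathbb R^3$ with Anosov geodesic flow if and only if its genus is at least $2$.*

Both the approximate shape and the approximate metric can be prescribed. Let $g_E$ be the Euclidean metric. An embedding $f$ of $(M,g)$ is *strictly short* if $f^*g_E<g$.

**Theorem 2.** *Let $(M,g)$ be a closed orientable surface of negative curvature, let $f_0:M\to\mathbb R^3$ be a smooth strictly short embedding, and let $\varepsilon>0$. There is a smooth embedding $f:M\to\mathbb R^3$ such that $f^*g_E$ is Anosov and*
$$|f-f_0|<\varepsilon,\qquad (1-\varepsilon)g\le f^*g_E\le(1+\varepsilon)g .$$

Both results come from a smoothing theorem. A *polyhedral surface* is a closed surface embedded in $\mathbb R^3$ as a finite simplicial complex. The *cone angle* at a vertex is the sum of the face angles there. Bi-Lipschitz constants refer to intrinsic metrics.

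**Theorem 3.** *Let $P$ be a polyhedral surface all of whose cone angles lie in the open interval $(2\pi,2\pi\Lambda)$. For every $\varepsilon>0$ there are a smooth embedded Anosov surface $S\subset\mathbb R^3$ and a $\Lambda$-bi-Lipschitz homeomorphism $P\to S$ that moves points by less than $\varepsilon$.*

Hisakawa, Kaji and Kawai [HKK] give embedded polyhedra of every genus at least $2$ with all cone angles equal to $13\pi/6$. Their genus-two example has $24$ vertices. So Theorem 3 already gives the existence statement in Theorem 1. In Section 6 we independently construct the polyhedra needed for Theorem 2.

**Corollary 4.**

1. *Every smooth closed surface of genus at least $2$ in $\mathbb R^3$ is isotopic to an arbitrarily $C^0$-close Anosov surface.*
2. *The Anosov surfaces in all these statements can be chosen real-analytic and with focal points.*
3. *Every Riemannian $3$-manifold contains embedded Anosov surfaces of every genus at least $2$.*

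Abstract Anosov surfaces with focal points were found by Gulliver [Gu]. The question of constructing embedded ones is raised in [DV2].

### Idea of the proof

The edges of $P$ can be rounded with nonpositive curvature. The difficulty is at the vertices, since smoothing an extreme point of the convex hull must create positive curvature.

Near a vertex the surface is a cone over a spherical curve of length greater than $2\pi$. We deform this curve to a great circle, very slowly as a function of $\log r$, where $r$ is the distance to the vertex. A geodesic passing the vertex sweeps out an arc of length about $\pi$ on the curve. To first order it is defocused if that arc is being stretched as $r$ increases. So we need to stretch every arc of length $\pi$, while shorter arcs may shrink.

The key step, Lemma 3.2, shows that stretching can be redistributed along a curve at will. Only the total length needs to increase, and so an arbitrarily small excess of cone angle is enough. The construction gives no useful bounds on the curvature of the resulting surfaces.

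### Results used

Besides standard facts, the constructions use four theorems. The last two are needed only in Section 6.

* **Eberlein [Eb].** A closed surface without conjugate points is Anosov if no nonzero normal Jacobi field is bounded on all of $\mathbb R$.
* **Grayson [Gr].** Under curve shortening flow, a smooth simple closed curve on a closed surface stays embedded. Either it shrinks to a point in finite time, or it exists for all time and its curvature tends uniformly to zero.
* **Nash and Kuiper [Na, Ku].** A strictly short embedding of a closed Riemannian surface in $\mathbb R^3$ is a uniform limit of $C^1$ isometric embeddings.
* **Colin de Verdière and Marin [CM].** A closed orientable Riemannian surface has geodesic triangulations of arbitrarily small mesh whose angles all lie in a fixed compact subinterval of $(0,\pi/2)$.

## 2. A criterion for the Anosov property

Let $UM$ be the unit tangent bundle of a surface, $X$ the geodesic vector field, and $K$ the Gaussian curvature. For $w\in C^\infty(UM)$ put
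$$\mathcal R(w)=Xw+w^2+K .$$
The following is a form of the standard criterion using monotone quadratic forms; compare [Le].

**Lemma 2.1.** *If $M$ is closed and $\mathcal R(w)<0$ for some $w$, then $M$ is Anosov.*

*Proof.* Let $J\not\equiv0$ solve $J''+KJ=0$ along a geodesic, and put $Q=J(J'-wJ)$. By compactness there are $c,c'>0$ with
$$Q'=(J'-wJ)^2-\mathcal R(w)J^2\ \ge\ c(J^2+J'^2)\ \ge\ c'|Q| .$$
So $Q$ is strictly increasing, and $J$ cannot vanish twice. Moreover, $|Q|$ grows exponentially in at least one time direction. If $J$ were bounded, then $J''$, $J'$ and $Q$ would be bounded too. Eberlein's theorem now applies. ∎

## 3. Expanding families of spherical curves

A *family* is a smooth map $\gamma:I\times(\mathbb R/2\pi\mathbb Z)\to S^2$, where $I$ is a compact interval and each $\gamma(t,\cdot)$ is an embedding. Subscripts $t,s,\sigma$ denote derivatives. Put
$$m=|\gamma_s|,\qquad \partial_\sigma=m^{-1}\partial_s,\qquad T=\gamma_\sigma,\qquad n=\gamma\times T .$$
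Thus $\sigma$ is arc length, and $T_\sigma=\kappa n-\gamma$, $n_\sigma=-\kappa T$, where $\kappa$ is the geodesic curvature. Define the normal velocity and the *stretching rate* by
$$V=\langle\gamma_t,n\rangle,\qquad k=-\kappa V .$$
The function $k$ does not depend on how the curves are parametrized. Every family has a *normal parametrization*, in which $\gamma_t=Vn$. In it,
$$m_t=km,\qquad n_t=-V\gamma-V_\sigma T. \tag{1}$$
In particular, the length $\ell(t)$ satisfies $\ell'=\int k\,d\sigma$.

We call the family **expanding at time $t$** if $k\,d\sigma$ has positive integral over every arc of length $\pi$ of $\gamma(t,\cdot)$. Averaging over these arcs then gives $\ell'(t)>0$.

For a smooth function $h(t,s)$, let $\gamma^h=\cos h\,\gamma+\sin h\,n$. If $\sup|h|$ is small, this normal graph is again a family, whatever the derivatives of $h$. We have
$$\partial_\sigma\gamma^h=jT+h_\sigma\nu,\qquad j=\cos h-\kappa\sin h,\qquad \nu=\cos h\,n-\sin h\,\gamma. \tag{2}$$

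### The saddle family

Let $C_t=\{(x,y,z)\in S^2: z=txy\}$. Parametrize these curves normally, starting from $(\cos s,\sin s,0)$.

**Lemma 3.1.** *There are $t_0,c,C>0$ such that, for $0\le t\le t_0$,*
$$V^2+V_\sigma^2\ge c,\qquad |V_t|\le C|V|,\qquad \kappa=-t\,b(t,s)V\ \text{ with } b\ge2 .$$
*The family is expanding for $0<t\le t_0$.*

*Proof.* We have $V(0,s)=\frac12\sin2s$. The four points $(\pm1,0,0)$, $(0,\pm1,0)$ lie on every $C_t$, so $V$ vanishes at $s\in\frac\pi2\mathbb Z$ for all $t$. For small $t$ these are its only zeros, and they are simple.

The half-turns about the $x$- and $y$-axes preserve $C_t$, so $\kappa$ also vanishes at the four points. Hence $V_t/V$ and $\kappa/V$ are smooth. At $t=0$ we have $\kappa=0$ and $\kappa_t=V_{ss}+V=-3V$. Therefore $\kappa=-(3t+O(t^2))V$, and $k=tbV^2$ is positive except at four points. ∎

### Redistributing the stretching

Put $\omega_\gamma=km$, so that $k\,d\sigma=\omega_\gamma\,ds$. For a function $u(t,s)$ let
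$$\|u\|_*=\sup\Big\{\Big|\int_{s_1}^{s_2}u(t,s)\,ds\Big| : t\in I,\ 0\le s_2-s_1\le2\pi\Big\}.$$

**Lemma 3.2.** *Let $\gamma$ be a family, $E(t,s)$ a smooth function, and $\eta>0$. There is a family $\tilde\gamma$, equal to $\gamma$ outside $\operatorname{supp}E$, such that*
$$|\tilde\gamma-\gamma|+|\tilde\gamma_s-\gamma_s|<\eta,\qquad \|\omega_{\tilde\gamma}-\omega_\gamma-E_s\|_*<\eta .$$

The proof is a finite iteration in the style of Nash [Na]. Each step adds a small, fast travelling wave, which transports length along the curve much as in Taylor's swimming sheet [Ta].

*Proof.* It suffices to prove the following claim.

> For every $\eta>0$ there are a family $\tilde\gamma$ and a smooth function $\tilde E$ such that $\tilde\gamma=\gamma$ and $\tilde E=0$ outside $\operatorname{supp}E$, the first inequality of the lemma holds, and
> $$\sup|\tilde E|\le\tfrac12\sup|E|,\qquad \|(\omega_{\tilde\gamma}+\tilde E_s)-(\omega_\gamma+E_s)\|_*<\eta .$$

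Indeed, $\|\tilde E_s\|_*\le2\sup|\tilde E|$, so finitely many applications with small enough tolerances prove the lemma.

Let $e=\sup|E|>0$. Choose a smooth function $\chi(t,s)\in[0,1]$ that is $0$ where $|E|\le e/4$ and $1$ where $|E|\ge e/2$. The sign $\varsigma$ of $E$ is locally constant near $\operatorname{supp}\chi$. For a large integer $N$ put
$$A=\chi\sqrt{2m|E|},\qquad \theta=N^3s-\varsigma N^7t,\qquad h=N^{-5}A\sin\theta,\qquad \tilde\gamma=\gamma^h .$$
With constants depending on $\gamma$, $E$ and $\chi$,
$$h=O(N^{-5}),\quad h_\sigma=O(N^{-2}),\quad h_{\sigma\sigma}=O(N),\quad h_t=O(N^2).$$
By (2), the first inequality holds for large $N$, and
$$\tilde m=m(1+O(N^{-4})),\qquad \tilde n=(1+O(N^{-4}))(j\nu-h_\sigma T).$$
Also
$$\tilde\gamma_t=h_t\nu+\gamma_t+O(N^{-5}),\qquad \tilde\gamma_{\sigma\sigma}=j(\kappa n-\gamma)+h_{\sigma\sigma}\nu-h_\sigma^2\tilde\gamma+O(N^{-2})\,T .$$
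Taking inner products with $\tilde n$ gives
$$\tilde V=V+h_t+O(N^{-2}),\qquad \tilde\kappa=\kappa+h_{\sigma\sigma}+O(N^{-3}).$$
Consequently
$$\omega_{\tilde\gamma}=\omega_\gamma-m\kappa h_t-mVh_{\sigma\sigma}-mh_{\sigma\sigma}h_t+O(N^{-1}). \tag{3}$$
The second and third terms oscillate in $s$ with frequency $N^3$. Integration by parts shows that their $\|\cdot\|_*$ norms are $O(N^{-1})$.

For the fourth term, we have
$$mh_{\sigma\sigma}=-N\frac Am\sin\theta+N^{-2}\Big[\Big(\frac Am\Big)_s+\frac{A_s}m\Big]\cos\theta+O(N^{-5}),$$
$$h_t=-\varsigma N^2A\cos\theta+O(N^{-5}).$$
Put $B=\varsigma A^2/(2m)=\chi^2E$. Multiplying gives
$$\begin{aligned}-mh_{\sigma\sigma}h_t&=-N^3B\sin2\theta+B_s(1+\cos2\theta)+O(N^{-3})\\&=\partial_s\big[B(1+\tfrac12\cos2\theta)\big]+\tfrac12B_s\cos2\theta+O(N^{-3}).\end{aligned}$$
Here $\|B_s\cos2\theta\|_*=O(N^{-3})$. So (3) gives the last inequality of the claim for large $N$, with
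$$\tilde E=E-B(1+\tfrac12\cos2\theta)=E\,(1-\chi^2-\tfrac12\chi^2\cos2\theta).$$
Finally, $|\tilde E|\le(1-\frac12\chi^2)|E|\le e/2$, by the choice of $\chi$. ∎

**Proposition 3.3.** *Let $\Gamma\subset S^2$ be a smooth simple closed curve of length $|\Gamma|>2\pi$ that contains no great semicircle. There is a family on $[0,1]$ that traces $C_t$ for small $t$, ends at $\Gamma$, and is expanding for all $t\in(0,1]$. We may also require that $k<0$ at some point with $0<t<1$.*

The last requirement is used only to produce focal points.

*Proof.* **Step 1: a family that is shorter than $\Gamma$.** Run curve shortening flow from $\Gamma$. The length immediately drops below $|\Gamma|$. By Grayson's theorem there are two cases.

Suppose the curvature tends to zero. Along a sequence of times the curves converge in $C^1$ to a great circle, which is covered once because they are embedded. So we reach a $C^1$-small graph over a great circle, and we flatten this graph.

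Otherwise the curve enters an open hemisphere. Identify the hemisphere stereographically with the unit disc. The homotheties $\zeta\mapsto c\zeta$, $0<c\le1$, do not increase spherical lengths there. Choose any smooth planar isotopy from the curve to a circle centred at $0$. Shrink the curve by homotheties, perform a very small copy of this isotopy, and enlarge the resulting circle to a great circle.

In both cases we reach a great circle through curves shorter than $\Gamma$. Rotate it to $C_0$. Now reverse the whole path, precede it by a short excursion along the saddle family and back, and reparametrize time smoothly at the junctions.

We obtain a family on $[0,1]$ that traces $C_t$ for small $t$, ends at $\Gamma$, and has $\ell(t)<\ell(1)$ for $t<1$. At $t=1$ it is reversed curve shortening, so $k$ is a positive multiple of $\kappa^2$. Since $\Gamma$ contains no great semicircle, the family is expanding near $t=1$. The next two steps change nothing near $t=0$ or $t=1$.

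**Step 2: making the length increase.** There is a smooth function $L\ge\ell$ with $L'>0$ on $(0,1]$ and $L=\ell$ near $0$ and $1$. To construct it, follow $\ell$ briefly, climb quickly to a level just below $\ell(1)$, rise slowly until meeting the graph of $\ell$ near $t=1$, and round the corners.

The function
$$\Psi(x)=\frac1{2\pi}\int_0^{2\pi}\sqrt{1+x\cos^2s}\,ds$$
is a diffeomorphism $[0,\infty)\to[1,\infty)$. Put $u=\Psi^{-1}(L/\ell)$ and $b=\chi\sqrt{u+\eta}$, where $\chi\in C_c^\infty(0,1)$ equals $1$ on $\operatorname{supp}u$. Then $b^2=u+\eta\chi^2$. For small $\eta>0$, the function $\ell\,\Psi(b^2)$ has positive derivative on $(0,1]$.

Parametrize the curves with constant speed $m=\ell/2\pi$, and let $h=N^{-1}mb\sin Ns$. By (2), the length of $\gamma^h$ is
$$m\int_0^{2\pi}\sqrt{j^2+b^2\cos^2Ns}\,ds,\qquad\text{where } |j-1|+|j_t|=O(N^{-1}).$$
This converges in $C^1$ to $\ell\,\Psi(b^2)$, and the family is unchanged outside $\operatorname{supp}\chi$. Taking $N$ large, we may assume from now on that $\ell'>0$ on $(0,1]$.

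**Step 3: making every arc of length $\pi$ expand.** Again use constant speed. Put
$$\omega_0=\frac{\ell'(t)}{2\pi}(1+2\cos Js).$$
For a large fixed integer $J$ and all $t>0$, its integral over every arc of length $\pi$ is positive.

Choose $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$ and $\max\chi=1$, such that $\gamma$ is expanding at every $t>0$ with $\chi(t)<1$. Then
$$\omega_*=(1-\chi)\omega_\gamma+\chi\omega_0$$
has positive integral over every arc of length $\pi$ for $t>0$. For $t\in\operatorname{supp}\chi$, compactness gives a uniform positive lower bound, valid also for arcs of length close to $\pi$.

The function $\omega_*-\omega_\gamma$ has mean zero in $s$. It therefore equals $E_s$ for a smooth $E$ that vanishes where $\chi$ does. Lemma 3.2, with $\eta$ small, now gives an expanding family. At a time when $\chi=1$, the function $\omega_*$ has negative integral over some short arc. For small $\eta$ the same is true of $\omega_{\tilde\gamma}$, so $k<0$ somewhere. ∎

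## 4. Smoothing a cone

Fix a family from Proposition 3.3, in normal parametrization. Choose $t_0\in(0,\frac12)$ so that it is the saddle family on $[0,t_0]$ and Lemma 3.1 holds there. Constants in this section depend on the family but not on the small parameter $\delta\in(0,t_0/4)$.

Round the corner of the concave function $\min\{t,\delta(1-t)\}$ to get a smooth function $p$ on $[0,1]$ with
$$p(t)=t\ \text{ near }0,\qquad p(t)=\delta(1-t)\ \text{ for }t\ge2\delta,$$
$$0<p\le\min\{t,\delta\}\ \text{ on }(0,1),\qquad -\delta\le p'\le1 .$$
Let $\tau:\mathbb R\to(0,1)$ solve $\tau'=p(\tau)$, with $\tau(\rho)=e^\rho$ near $-\infty$. Put
$$F(\rho,s)=r\,\gamma(\tau(\rho),s),\qquad r=e^\rho .$$
Let $S_\delta$ be the image of $F$ together with the origin. Near the origin it is the saddle $z=xy$. It meets each sphere about the origin transversally in one simple closed curve. Hence it is a smooth, properly embedded plane.

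From now on, functions of $t$ are evaluated at $t=\tau(\rho)$. Since $F_\rho=r(\gamma+pVn)$ and $F_s=rmT$, the induced metric is
$$g=r^2(a^2d\rho^2+m^2ds^2),\qquad a=\sqrt{1+p^2V^2}.$$
We describe a unit vector by its angle $\alpha$ from $\partial_\rho$ towards $\partial_s$.

**Proposition 4.1.** *For all sufficiently small $\delta$:*

1. *$\operatorname{Hess}(r^2/2)\ge g/2$ on $S_\delta$.*
2. *There is $v\in C^\infty(US_\delta)$ with $Xv+2v^2+K\le0$. For large $r$,*
$$\tau=1-c_\delta r^{-\delta},\qquad v=\delta c_\delta r^{-1-\delta}\,W(\tau,s,\alpha), \tag{4}$$
*where $c_\delta>0$ and $W$ is smooth up to $t=1$.*
3. *$S_\delta$ has focal points.*

*Proof.* **Curvature.** A unit normal is $\mathbf n=(n-pV\gamma)/a$. By (1), the second fundamental form is
$$\mathrm{II}=\frac ra\Big[\big(p(1+p')V+p^2V_t+p^3V^3\big)d\rho^2+2pV_\sigma\,m\,d\rho\,ds+(\kappa+pV)m^2ds^2\Big].$$
Thus $|\mathrm{II}|=O(1/r)$, while $\langle F,\mathbf n\rangle=O(\delta r)$. Part 1 follows from $\operatorname{Hess}(r^2/2)=g+\langle F,\mathbf n\rangle\mathrm{II}$.

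Taking determinants gives
$$a^4r^2K=\big(p(1+p')V+p^2V_t+p^3V^3\big)(\kappa+pV)-p^2V_\sigma^2 .$$
Suppose $t\le t_0$. By Lemma 3.1, the first factor is $pV$ times a number at least $\frac12$. The second is $-V$ times a number at least $2t-p\ge p$. Hence
$$r^2K\le-\frac{p^2(V^2+V_\sigma^2)}{2a^4}\le-c_0p^2\qquad(t\le t_0). \tag{5}$$
For $t\ge t_0/2$ we have $p'=-\delta$ and $p\le\delta$, so
$$r^2K=-p\,(k+O(\delta))\qquad(t\ge t_0/2). \tag{6}$$

**A transport inequality.** By compactness there is $c>0$ such that $k-c$ has positive integral over every arc of length $\pi$, for all $t\in[t_0/2,1]$. For such $t$, lift the curve to the arc-length line and let $H(\sigma)$ be a primitive of $k-c$. Then $H(\sigma)>H(\sigma-\pi)$ for all $\sigma$.

Choose a smooth nondecreasing function $\psi:[0,\pi]\to[0,1]$ that is $0$ near $0$ and $1$ near $\pi$. For $0\le\alpha\le\pi$ put
$$Y=H(\sigma)-(1-\psi(\alpha))H(\sigma+\alpha)-\psi(\alpha)H(\sigma+\alpha-\pi),$$
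and extend $Y$ to be $\pi$-periodic in $\alpha$. Adding a constant to $H$ does not change $Y$, so $Y$ descends to the closed curve.

Near $\alpha=i\pi$, $i\in\mathbb Z$, we have $Y=H(\sigma)-H(\sigma+\alpha-i\pi)$. So $Y$ is smooth and vanishes where $\sin\alpha=0$. Thus $W=Y/\sin\alpha$ is smooth in $(t,s,\alpha)$, and
$$\begin{aligned}\sin\alpha\,(W_\sigma-W_\alpha)-\cos\alpha\,W&=Y_\sigma-Y_\alpha\\&=k-c-\psi'(\alpha)\big[H(\sigma+\alpha)-H(\sigma+\alpha-\pi)\big]\\&\le k-c .\end{aligned}\tag{7}$$
The middle line is written for $\alpha\in[0,\pi]$. The inequality holds for all $\alpha$ by periodicity.

**The function $v$.** Choose a smooth $\zeta(t)\in[0,1]$ that vanishes near $[0,t_0/2]$ and equals $1$ on $[t_0,1]$. Define
$$v=r^{-1}p\,\zeta^2\,W .$$
This vanishes near the origin and has the form (4) for large $r$.

Liouville's formula for geodesics in orthogonal coordinates gives
$$rX=\frac{\cos\alpha}a\,\partial_\rho+\sin\alpha\,\partial_\sigma+\frac{a_\sigma\cos\alpha-(1+pk)\sin\alpha}{a}\,\partial_\alpha. \tag{8}$$
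Here $a-1$ and $a_\sigma$ are $O(\delta^2)$. On the support of $v$ we have $\partial_\rho p=-\delta p$ and $\partial_\rho t=p\le\delta$. Therefore
$$r^2(Xv+2v^2)=p\,\zeta^2\big[\sin\alpha\,(W_\sigma-W_\alpha)-\cos\alpha\,W\big]+O(\delta p\zeta).$$
Combining this with (6) and (7), we obtain
$$r^2(Xv+2v^2+K)\le p\,(-c\zeta^2+C\delta\zeta)+(1-\zeta^2)\,r^2K .$$
By (5), the last term is never positive. There are three cases.

* If $\zeta=0$, the first term vanishes.
* If $\zeta\ge\frac12$, the first term is negative for small $\delta$.
* If $0<\zeta<\frac12$, then $t\in[t_0/2,t_0]$ and $\delta/2\le p\le\delta$. The first term is at most $C^2\delta^3/(4c)$. The second is at most $-\frac3{16}c_0\delta^2$, by (5).

This proves part 2.

**Focal points.** Let $k(t_*,s_*)<0$, where necessarily $t_*>t_0$. By (6) there is $c_1>0$ such that $K\ge c_1\delta/r^2$ in the region $|t-t_*|,|s-s_*|\le c_1$.

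Start a geodesic at $(t_*,s_*)$ with $\alpha=0$, and let $r_*$ be its initial radius. By (8),
$$\frac{d\alpha}{d\rho}=a_\sigma-(1+pk)\tan\alpha,\qquad \frac{ds}{d\rho}=\frac am\tan\alpha .$$
So $\alpha$ and $ds/d\rho$ remain $O(\delta^2)$, and the geodesic stays in the region at least until $r=r_*e^{c_1/\delta}$.

In the region, the Jacobi field with $J(0)=1$, $J'(0)=0$ is concave while positive. After length $r_*$ it has $J'\le-c_2\delta/r_*$ for some $c_2>0$. It therefore vanishes within length $O(r_*/\delta)$, before the geodesic leaves the region. This gives a focal point. ∎

## 5. Proof of Theorem 3

Move the vertices of $P$ slightly so that no two adjacent faces are coplanar. This preserves embeddedness and the hypothesis on angles, and its distortion is arbitrarily small. We choose the small parameters below in the order $\eta,r_0,r_1,\beta,\delta,\lambda$.

### Step 1. Rounding the edges

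Fix a smooth even function $\varphi$ with $\varphi(\xi)=|\xi|$ for $|\xi|\ge1$ and $\varphi''>0$ on $(-1,1)$. Then $\varphi-\xi\varphi'>0$ on $(-1,1)$.

For an edge of length $l$, choose Euclidean coordinates in which the edge is $\{x=z=0,\ 0\le y\le l\}$ and its two faces lie in $z=c|x|$, with $c>0$. For small $r_0$, choose a smooth concave function $b$ on $[0,l]$ such that

* $b(y)=\min\{y,l-y\}$ within $r_0$ of the endpoints;
* $b''<0$ on $(r_0,l-r_0)$;
* $b(l/2)\ge l/4$.

Replace the strip $|x|<\eta b(y)$ of the two faces by the graph
$$z=c\,\eta b(y)\,\varphi(\xi),\qquad \xi=\frac x{\eta b(y)} .$$
This takes place inside a thin double cone about the edge. For small $\eta$, independently of $r_0$, these double cones meet one another and the other faces only at vertices. Rounding every edge therefore gives an embedded surface $\Sigma$. The complement $\Sigma^\circ$ of its vertices is smooth.

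A direct computation gives
$$z_{xx}z_{yy}-z_{xy}^2=c^2\,\frac{b''}b\,\varphi''(\xi)\big(\varphi(\xi)-\xi\varphi'(\xi)\big).$$
So $K\le0$ on $\Sigma^\circ$, and $K<0$ exactly on the parts of the open strips where $r_0<y<l-r_0$.

In the ball $B(q,r_0)$ about a vertex $q$, the surface $\Sigma$ is a cone over a smooth simple closed curve $\Gamma_q$. As $\eta\to0$, its length tends to the cone angle at $q$, so we may assume $|\Gamma_q|>2\pi$. The curve consists of great arcs shorter than $\pi$, separated by open arcs of nonzero curvature. Thus Proposition 3.3 applies to $\Gamma_q$.

We also need a map $P\to\Sigma$ of small distortion. In the $(x,z)$-plane, let $e_0(u)$ be the unit-speed parametrization of $z=c|x|$ with $e_0(0)=0$. Let $e_1(u)$ parametrize $z=c\varphi(x)$, agreeing with $e_0$ for $|u|\ge\eta^{-1/2}$ and having constant speed in between. That speed is $1+O(\sqrt\eta)$. Near the edge use
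$$\big(y,\ \eta b\,e_0(u/\eta b)\big)\longmapsto\big(y,\ \eta b\,e_1(u/\eta b)\big),$$
and use the identity elsewhere. Here $(y,u)$ are isometric coordinates on the two faces. Since $|b'|\le1$, the $y$-derivative of the right side is $(1,O(\sqrt\eta))$, and its $u$-derivative is $(0,e_1')$. So the map is $(1+O(\sqrt\eta))$-bi-Lipschitz and moves points by $O(\sqrt\eta)$.

Fix $\eta$. Choose $r_0<\eta l/8$ for every edge, so small that the closed balls $\bar B(q,2r_0)$ are disjoint and meet only faces and strips incident to $q$.

### Step 2. A solution of $\mathcal R<0$ away from the vertices

**Claim.** *Every maximal geodesic of $\Sigma^\circ$ meets $\{K<0\}$.*

Suppose that $K=0$ along a maximal geodesic. The flat ends of the strips lie in the balls $\bar B(q,2r_0)$, since $\eta$ is small. So any component of the geodesic outside these balls is a straight segment in the unmodified part of one face.

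By convexity, the endpoints of this segment lie on two different balls. It therefore runs within $2r_0$ of the edge joining their centres. At $y=l/2$, however, the unmodified part of the face has $|x|\ge\eta l/4>2r_0$. So there is no such component, and the geodesic stays in a single ball $\bar B(q,2r_0)$.

At points of this ball where $K=0$, the tangent plane contains $q$. Thus $(r^2/2)''=1$ along the geodesic, where $r$ is the distance to $q$. In one time direction $r$ increases. In that direction the geodesic cannot end at the vertex and must leave the ball. This contradiction proves the claim.

Let $\phi_t$ be the local geodesic flow of $\Sigma^\circ$, and let $\xi$ be a unit vector over $\{K=0\}$. By the claim, $\phi_{t_1}\xi$ lies over $\{K<0\}$ for some $t_1\in\mathbb R$. Choose a bump function $u\ge0$ with $u(\xi)>0$. Take its support so small that it can be flowed for time $t_1$ and then lies over $\{K<0\}$. Put
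$$\psi_\xi=-\int_0^{t_1}u\circ\phi_{-t}\,dt,$$
extending each integrand by zero. This function is smooth and compactly supported in $U\Sigma^\circ$, and
$$X\psi_\xi=u\circ\phi_{-t_1}-u .$$
Hence $X\psi_\xi\le0$ over $\{K=0\}$, with strict inequality at $\xi$.

Let $G_0$ be a smooth function on $U\Sigma^\circ$ equal to $-X(r^2/2)$ in each $B(q,r_0)$. In these balls $XG_0=-1$. The unit vectors over $\{K=0\}$ outside these open balls form a compact set. Adding to $G_0$ a large multiple of a finite sum of functions $\psi_\xi$, we obtain $G$ with $XG<0$ over all of $\{K=0\}$. Moreover, $G=-X(r^2/2)$ near each $\bar B(q,r_1)$, for some $r_1\in(0,r_0)$.

Put $w_0=\beta G$. For small $\beta>0$,
$$\mathcal R(w_0)=\beta XG+\beta^2G^2+K<0\qquad\text{on }U\Sigma^\circ. \tag{9}$$
To see this, first consider the compact part outside the balls $B(q,r_1)$. There $K\le0$, the function $XG$ is uniformly negative near $\{K=0\}$, and $K$ is uniformly negative elsewhere. Inside the balls, $\mathcal R(w_0)\le-\beta+\beta^2r_1^2$. Fix $\beta$ satisfying (9) and $\beta r_1^2<\frac14$.

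### Step 3. Smoothing the vertices

Place a vertex $q$ at the origin. Let $\gamma$, $S_\delta$ and $v$ be given by Propositions 3.3 and 4.1 for $\Gamma_q$.

The rescaled surface $\lambda S_\delta$ is parametrized by $r\gamma(\tau_\lambda(r),s)$, where $\tau_\lambda(r)=\tau(\log(r/\lambda))$. It carries the rescaled function $v_\lambda=\lambda^{-1}v$, and both inequalities of Proposition 4.1 remain true. By (4), on the annulus $r_1/2\le r\le r_1$ and for small $\lambda$,
$$1-\tau_\lambda=c_\delta(\lambda/r)^\delta,\qquad v_\lambda=\delta c_\delta(\lambda/r)^\delta\,r^{-1}W(\tau_\lambda,s,\alpha).$$
Both tend to zero in $C^\infty$ as $\lambda\to0$.

Choose a cutoff $\chi(r)\in[0,1]$ equal to $1$ near $[0,r_1/2]$ and to $0$ near $[r_1,\infty)$. Inside $B(q,r_1)$, replace $\Sigma$ and $w_0$ by
$$r\,\gamma(t(r),s),\quad t(r)=1-\chi(r)(1-\tau_\lambda(r)),\qquad w=-\beta X(r^2/2)+\chi v_\lambda .$$
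On the annulus, $v_\lambda$ is transferred to the new surface using the coordinates $(r,s,\alpha)$. Doing this at every vertex gives a smooth closed surface $S$ and a smooth function $w$ on $US$. The surface is embedded, because it meets each sphere of radius at most $r_1$ about $q$ in a simple closed curve.

For $r\le r_1/2$, Proposition 4.1 gives
$$\mathcal R(w)\le(Xv_\lambda+2v_\lambda^2+K)-\tfrac12\beta+2\beta^2r^2<0 .$$
On the annulus, $S$ and $w$ converge smoothly to $\Sigma$ and $w_0$ as $\lambda\to0$. So (9) gives $\mathcal R(w)<0$ there for small $\lambda$. Elsewhere nothing has changed. By Lemma 2.1, $S$ is Anosov.

Finally, let $\hat\gamma$ be a constant-speed reparametrization of $\gamma$. Map $\Sigma$ to $S$ near $q$ by
$$r\hat\gamma(1,s)\longmapsto r\hat\gamma(t(r),s).$$
For small $\lambda$ we have $|r\,t'(r)|\le2\delta$. The singular values of this map are therefore within $O(\delta)$ of $1$ and of $\ell(t)/\ell(1)$. Since the family is expanding, $2\pi\le\ell(t)\le\ell(1)=|\Gamma_q|$.

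The composite $P\to\Sigma\to S$ thus has bi-Lipschitz constant at most
$$(1+O(\sqrt\eta))\,(1+O(\delta))\,\max_q\frac{|\Gamma_q|}{2\pi},$$
and it moves points by at most $O(\sqrt\eta)+2r_1$. With the parameters small in the stated order, these bounds are less than $\Lambda$ and $\varepsilon$. ∎

## 6. Polyhedra with negative curvature at every vertex

Burago and Zalgaller [BZ] construct piecewise linear isometric embeddings of polyhedral metrics; see also the account in [LT]. Their embeddings have extra vertices of cone angle exactly $2\pi$, so Theorem 3 does not apply to them directly. We use an explicit version of their folding and then perturb it.

**Proposition 6.1.** *Let $(M,g)$, $f_0$ and $\varepsilon$ be as in Theorem 2. There are a polyhedral surface $P$ with all cone angles in $(2\pi,2\pi+\varepsilon)$ and a $(1+\varepsilon)$-bi-Lipschitz homeomorphism $M\to P$ within $\varepsilon$ of $f_0$.*

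*Proof.* Choose $\lambda>1$ such that $f_0$ is strictly short for $\lambda^{-2}g$. By Nash–Kuiper, there is a $C^1$ isometric embedding $f$ of $(M,\lambda^{-2}g)$ within $\varepsilon/2$ of $f_0$. Take the triangulations of [CM]. Below, $o(1)$ refers to their mesh tending to zero.

Replace each geodesic triangle by the Euclidean triangle $\Delta$ with the same side lengths. Call the resulting cone surface $M'$. Since $g$ has negative curvature, every angle strictly increases. It increases by $o(1)$, and the vertex degrees are bounded. So all cone angles of $M'$ lie in $(2\pi,2\pi+o(1))$. Riemannian barycentric coordinates give a $(1+o(1))$-bi-Lipschitz homeomorphism $M\to M'$.

Let $\Delta'\subset\mathbb R^3$ be the oriented triangle spanned by the $f$-images of the vertices of $\Delta$. Consider the triangles $\Delta'$ around one vertex, rescaled to unit size. Since $df$ is uniformly continuous, they are within $o(1)$ of a *flat model*: an embedded planar star of acute triangles, with each $\Delta$ congruent to $\lambda\Delta'$. Up to rigid motions, the flat models that occur form a compact set.

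**Folding.** Let $AB$ be an edge of $\Delta'$, with midpoint $o$, length $2d$ and perpendicular bisector plane $\Pi$. Let $2D$ be the length of the corresponding edge of $M'$. Let $\nu$ be the unit vector along the sum of the positive unit normals of the two triangles at $AB$. Put
$$\varrho=\sqrt{D^2-d^2},\qquad x_0=o+\varrho\nu\in\Pi .$$
Let $R$ be the circumradius of $\Delta$. Let $C$ be the point on the positive side of $\Delta'$ at distance $R$ from its three vertices. Then $C\in\Pi$. Define
$$\theta=\angle x_0oC,\qquad \Theta=\arccos\frac{\varrho}{|C-o|}.$$

In a flat model, put $\mu=\sqrt{\lambda^2-1}$ and let $R'>d$ be the circumradius of $\Delta'$. Then $\varrho=\mu d$, and $C$ lies at height $\mu R'$ above the circumcentre of $\Delta'$. Hence $0<\theta<\Theta<\pi/2$. By compactness, for small mesh all these objects are defined and these inequalities hold uniformly. So we can fix one integer $N$ such that always
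$$\eta:=\frac{\Theta-\theta}{2N}<\frac\theta4 .$$

Consider the $2N+2$ numbers
$$\theta/2,\ -\eta,\ \eta,\ \dots,\ -\eta,\ \eta,\ \theta/2 .$$
Let $\phi_i$ be the sum of the first $i$ of them, and $\vartheta_i$ the sum of their absolute values. Use polar coordinates in $\Pi$ about $o$, measuring angles from $\nu$ towards $C$. Let $x_i$ be the point with radius $\varrho/\cos\vartheta_i$ and angle $\phi_i$. Then $x_{2N+2}=C$.

Unfold the triangles $ox_ix_{i+1}$ by laying them side by side around $o$. The points $x_i$ then lie on the line through $x_0$ perpendicular to $ox_0$. Therefore
$$|x_{i+1}-x_i|=\varrho(\tan\vartheta_{i+1}-\tan\vartheta_i),\qquad |A-x_i|^2=D^2+\varrho^2\tan^2\vartheta_i .$$
So the fan of triangles $Ax_ix_{i+1}$ is isometric to a right triangle with leg $D$ and hypotenuse $R$. The same holds for $B$.

The acute triangle $\Delta$ is the union of six such right triangles around its circumcentre. The fans therefore fit together to give a piecewise linear isometric map $M'\to\mathbb R^3$, within $o(1)$ of $f$.

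**Embeddedness.** First consider a flat model, and let $\bar C$ be the circumcentre of $\Delta'$. The path $x_0x_1\dots C$ is simple, since the distance from $o$ strictly increases along it. Its interior vertices have $0<\phi_i<\theta$ and $|x_i-o|<|C-o|$. So, except for its endpoints, the path projects orthogonally into the open segment $o\bar C$.

The fan from $A$ is therefore embedded and projects into the triangle $Ao\bar C$. Over the three sides of that triangle lie exactly the segment $Ax_0$, the segment $AC$, and the path. It follows that the folded flat model is embedded.

Injectivity of a simplexwise linear map of a finite complex is an open condition on its vertices. Since $N$ is fixed, compactness shows that for small mesh our map is injective on each vertex star of the original triangulation.

It remains to exclude intersections between the images of disjoint triangles. Suppose these occur for arbitrarily small mesh. Rescale so that the larger of the two triangles has unit size. Since $f$ is a $C^1$ embedding, the two triangles stay a bounded distance apart, and along a subsequence $f$ converges there to a similarity onto a plane.

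In the limit each folded triangle projects into its own base triangle, the smaller of which may be a point. These base triangles are disjoint, because the triangles touching the larger one cover a neighbourhood of it of definite size. This is a contradiction.

Fix a sufficiently fine triangulation. We now have an embedded polyhedral surface isometric to $M'$. Its original vertices have cone angle greater than $2\pi$. The new vertices $C$ and $x_i$ have cone angle exactly $2\pi$.

**Increasing the new cone angles.** First repeat the construction with each $R$ replaced by a slightly smaller number. The six angles $\arcsin(D/R)$ at $C$ all increase, so the cone angle at $C$ now exceeds $2\pi$. The fans are still isometric to right triangles, so the other new vertices still have cone angle $2\pi$.

Next fix an edge $AB$. Its two paths join at $x_0$ to form a path from $C$ to the corresponding point $C'$ of the neighbouring triangle. When unfolded, this path is a straight segment. Move each interior vertex slightly towards $o$ along its ray, so that the unfolded vertices lie on a circular arc with the same endpoints, bulging towards $o$.

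Let $x$ be an interior vertex, with neighbours $x_\pm$ and unit vectors $u_\pm$ pointing to them. Now $\angle oxx_-+\angle oxx_+>\pi$, that is,
$$\langle o-x,\ u_-+u_+\rangle<0 .$$
Since $A-o\perp\Pi$, the same inequality holds with $A$ in place of $o$. Hence $\angle Axx_-+\angle Axx_+>\pi$, and likewise for $B$. The cone angle at $x$ therefore exceeds $2\pi$.

Take the first perturbation small and the second much smaller. Then embeddedness, the earlier strict inequalities and the approximation estimates all persist. ∎

## 7. Proofs of the remaining statements

**Proof of Theorem 2.** Let $\eta>0$. Proposition 6.1 and Theorem 3 give a smooth embedded Anosov surface $S$ and a $(1+\eta)$-bi-Lipschitz homeomorphism $\Phi:M\to S$ within $\eta$ of $f_0$. We replace $\Phi$ by a diffeomorphism onto $S$ in the standard way.

Mollify $\Phi$ at scale $h$ as an $\mathbb R^3$-valued map, using the exponential map of $M$, and project the result to $S$. Call this map $\Phi_h$. It converges uniformly to $\Phi$ as $h\to0$.

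Blow up $\Phi$ at scales $h\to0$ around any sequence of points. A subsequence converges to a $(1+\eta)$-bi-Lipschitz map of Euclidean planes, and $d\Phi_h$ converges to the derivative at $0$ of its unit-scale mollification. By Arzelà–Ascoli, such planar maps are locally uniformly close to isometries when $\eta$ is small. This estimate does not depend on $S$.

Thus, if first $\eta$ and then $h$ are small, $d\Phi_h$ is everywhere as close to a linear isometry as we wish. Then $\Phi_h$ is a covering map homotopic to a homeomorphism, hence a diffeomorphism. Take $f=\Phi_h$. ∎

**Proof of Theorem 1.** A closed orientable surface of genus at least $2$ has a hyperbolic metric. Any smooth embedding is strictly short for a large multiple of that metric, so Theorem 2 applies.

Conversely, an Anosov surface has no conjugate points [Kl]. This excludes the sphere. A torus without conjugate points is flat [Ho], and so it is not Anosov. ∎

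**Proof of Corollary 4.**

1. Approximate the given embedding as in the proof of Theorem 1. A close approximation lies in a tubular neighbourhood $M\times[-1,1]$ and is homotopic there to the zero section. It is therefore incompressible, and hence isotopic to the zero section by Waldhausen's classification of incompressible surfaces in products [Wa, §3].

2. For small $\lambda$, the surface of Section 5 contains a scaled copy of any prescribed compact part of $S_\delta$. So it has focal points, by Proposition 4.1. Both this property and the Anosov property persist under $C^3$-small changes of the embedding. Approximating a defining function of the surface by a polynomial gives a real-analytic example.

3. At small scales, a Riemannian metric in normal coordinates converges smoothly to the Euclidean metric after rescaling. A sufficiently small copy of a surface from Theorem 1, placed in such a chart, is therefore still Anosov. ∎
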